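# Breaking the quadratic barrier in time-varying networks: gossip, averaging and learning with short messages

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $n$ agents that exchange $O(\log n)$-bit messages over a connected graph which may change arbitrarily in every round. The best known distributed protocols for pooling their data, or just averaging it exactly, need $n^{2-o(1)}$ rounds. We give a randomized protocol that delivers any $k$ data items to all agents in $\tilde O(nk^{2/3})$ rounds, even against an adaptive adversary. Hence every function of the inputs can be computed in $\tilde O(n^{5/3})$ rounds. If the graph sequence is arbitrary but fixed in advance, the exact average can be computed in $\tilde O(n^{5/4})$ rounds. This answers a question of Augustine, Avin, Liaee, Pandurangan and Rajaraman. It also shows that cooperative learning can reach centralized accuracy with subquadratic delay.

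## 1. Introduction

Leonard and Olshevsky [LO] studied how fast a time-varying network can learn a vector from scattered measurements. They asked for faster protocols and for a general theory of decentralized learning. Behind both questions is a more basic one: how fast can a changing network pool its information? The two standard methods are diffusion and flooding the items one at a time. Both take about $n^2$ rounds in the worst case. We show that this is not necessary.

### 1.1 Model

There are $n$ nodes with distinct $O(\log n)$-bit identifiers and private randomness. Anonymous nodes can draw their identifiers at random. The nodes know a number $N$ with $n\le N\le 2n$; Corollary 2 removes this assumption.

In each round $t$, an adversary chooses a connected undirected graph $G_t$ on the nodes. The round has **three steps**. In each step, every node broadcasts one $O(\log n)$-bit message to its neighbors in $G_t$. Nothing relates $G_t$ to $G_{t+1}$, and degrees are unrestricted.

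Three steps allow the announce–offer–accept handshake used by the averaging algorithm of [NOOT]. Equivalently, this is the model of Kuhn, Lynch and Oshman [KLO] with each graph lasting three of their rounds. Such networks are called 3-stable in [HK].

An **adaptive** adversary chooses $G_t$ knowing everything that happened before round $t$, including all earlier coin tosses. An **oblivious** adversary fixes the whole sequence in advance, as in [LO].

In **$k$-gossip**, at most $k$ distinct $O(\log n)$-bit *tokens* are distributed arbitrarily among the nodes, and every node must learn all of them. The bound $k\le N$ is known to the nodes.

"With high probability" (w.h.p.) means with probability at least $1-n^{-c}$, for any prescribed constant $c$. The notation $\tilde O$ hides powers of $\log n$.

### 1.2 Best previous results

**Gossip.** Kuhn, Lynch and Oshman [KLO] solve $k$-gossip in $O(nk)$ rounds and count the nodes in $O(n^2)$ rounds. Haeupler and Karger [HK] use network coding to solve $n$-gossip in $O(n^2/\log n)$ rounds. Their further speedup for $T$-stable networks is only a constant factor when $T$ is constant. Linear time is possible with messages of polynomial length [KLO, HK, DV].

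A *token-forwarding* algorithm only stores, copies and forwards tokens. Dutta et al. [DPRSV] show that such algorithms need $\Omega(nk/\log n)$ rounds if the adversary sees the current messages before choosing the graph. For weaker adversaries, faster distributed algorithms were known only under extra assumptions:

- a well-mixed initial distribution of tokens [DPRSV];
- rapidly mixing graphs [DMP];
- restricted dynamics [AALPR].

For a general oblivious adversary, Augustine et al. [AALPR] give a *centralized* token-forwarding algorithm taking $\min\{nk,\tilde O((n+k)\sqrt n)\}$ rounds. They describe the existence of a distributed protocol significantly faster than $O(n^2)$ as "an important and basic open question".

**Averaging.** Nedić, Olshevsky, Ozdaglar and Tsitsiklis [NOOT] reach accuracy $\varepsilon$ in $O(n^2\log(1/\varepsilon))$ rounds. Quadratic time is necessary for a broad class of memoryless rules [OT]. Linear time is possible on fixed graphs [O], and acceleration is possible on slowly varying ones [D+].

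Random sketches [MS, KLO, CL] give accuracy $\varepsilon$ in $\tilde O(n/\varepsilon^2)$ rounds with short messages. This is again quadratic at $\varepsilon=n^{-1/2}$, the statistical accuracy of a mean of $n$ samples.

To my knowledge, no $O(n^{2-\delta})$-round distributed algorithm was known in this model for gossip, exact averaging or exact counting, even against an oblivious adversary.

### 1.3 New results

**Theorem 1 (gossip).** Against an adaptive adversary, $k$-gossip can be solved w.h.p. in $\tilde O(nk^{2/3})$ rounds. Moreover:

1. Against an oblivious adversary, a token-forwarding algorithm achieves the same bound. Each node sends at most one token and $O(\log n)$ control bits per round.
2. Suppose only that the union of the graphs in each successive window of $B$ rounds is connected, where $B\le n^{O(1)}$ is known. Then $\tilde O(Bnk^{2/3})$ rounds suffice.

Part 1 answers the question of [AALPR]. For $n^{\delta}\le k\le n^{3/4-\delta}$, it is polynomially faster than their centralized algorithm as well.

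**Corollary 2 (all functions).** Against an adaptive adversary, all nodes can compute $n$, and any function of their $O(\log n)$-bit inputs, w.h.p. in $\tilde O(n^{5/3})$ rounds. They need no knowledge of $n$ beyond the word length $\Theta(\log n)$.

**Theorem 3 (averaging).** Against an oblivious adversary, all nodes can compute the exact sum and average of their $O(\log n)$-bit integer inputs w.h.p. in $\tilde O(n^{5/4})$ rounds.

Section 6 applies these results to cooperative learning.

### 1.4 The idea

The main task is to spread a file of $f$ tokens from one node. We encode the file so that any $f$ distinct packets determine it. Nodes that cannot yet decode forward random packets from their stores.

By connectivity, every packet in circulation gains holders at an amortized rate of about $1/f$ per round. The adversary can take a packet out of circulation only by letting all its holders decode.

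We make this expensive by load balancing. In $H^2$ rounds we place $\Omega(H^2)$ distinct packets in the network, with at most $H$ at each node. During the next $H^2$ rounds, one of two things happens:

- $\Omega(H)$ nodes decode; or
- many of these packets stay in circulation and fill about $H^4/f$ storage slots, which is as much as $H^4/f^2$ nodes need.

For $H\approx f^{2/3}$, both outcomes cost about $f^{2/3}$ rounds per node. Flooding costs $f$ rounds per node.

The centralized algorithm of [AALPR] also relies on load balancing, and random forwarding is used in [HK]. Our balancing rule is a discrete version of the rule in [NOOT].

### 1.5 Conventions

Let $L=\lceil C\ln N\rceil$ for a sufficiently large constant $C$. All executions have polynomial length, so events of probability $e^{-\Omega(L)}$ can be excluded by union bounds. We assume that $n$ exceeds a suitable constant; otherwise flooding suffices.

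In a **poll**, each node may propose an $O(\log n)$-bit value. For $N$ rounds, every node then broadcasts the largest value it has seen. By connectivity, the maximum reaches a new node in each round until all nodes know it. So a poll lets the nodes elect a leader, make an announcement, or learn that there was no proposal.

## 2. Spreading one file

A *file* is a list of tokens.

**Proposition 4.** Suppose one node knows a file of $f$ tokens, where $1\le f\le LN$. Suppose all nodes know $f$ and a target $m\le N$. Against an adaptive adversary, w.h.p. at least $\min(m,n)$ nodes know the file after
$$O\big(L\,m f^{2/3}+f\sqrt{LN}\big)$$
rounds.

### 2.1 The protocol

Regard the tokens as the coefficients of a polynomial of degree less than $f$, over a field whose elements have $O(\log n)$ bits. A **packet** consists of a *label*, which is a field element, and the value of the polynomial at that label. Any $f$ distinct packets determine the file by interpolation, as in a Reed–Solomon code.

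Initially the source is **complete** and all other nodes are **incomplete**. A complete node can create a *fresh* packet in each round. Its label is the pair (own identifier, round number), so labels are never reused.

Each incomplete node has a **store**, initially empty. When it is given packets to store, it adds those it does not already have, but at most $f$ at a time. As soon as its store has at least $f$ packets, the node decodes the file and becomes complete. Its store is then frozen. Thus
$$\text{every store always contains fewer than } 2f \text{ packets.}\tag{1}$$

Put $H=16\lceil f^{2/3}\rceil$. Since $f\le LN$ and $n$ is large, $H\le n/2$. The protocol runs in **phases**. Each phase has $H^2$ scattering rounds followed by $H^2$ forwarding rounds.

**Scattering.** Each incomplete node starts with an empty *stack*, separate from its store. Its *height* $h_v$ is the size of its stack at the start of the current round. A complete node always has height $H$ and has a fresh packet on top. The three steps are:

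1. Every node announces its identifier and height.
2. Every node with a strictly lower neighbor offers its top packet to one of its lowest neighbors.
3. Every node that received offers accepts exactly one, from a highest offerer, and announces its choice.

Accepted packets are removed from the senders' stacks and then placed on the receivers' stacks. Packets that are merely overheard are ignored. Hence no packet is duplicated, no height exceeds $H$, and complete nodes receive nothing.

After the last scattering round, each incomplete node stores the packets in its stack, according to the rule above. We call these packets **scattered**, and we call that node their **owner**.

**Forwarding.** Every complete node broadcasts a fresh packet. Every incomplete node with a nonempty store broadcasts a uniformly random packet from it. Incomplete nodes store the packets they hear, again according to the rule above.

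### 2.2 Scattering places many distinct packets

**Lemma 5.** If a phase begins with at least $H$ incomplete nodes, it scatters at least $H^2/8$ packets.

*Proof.* Let $M$ be the total number of packets in the stacks of incomplete nodes. It never decreases during scattering. Suppose it remains below $H^2/8$. For $1\le x\le H-1$, define
$$F_x=\sum_{v\text{ incomplete}}\min(h_v,x).$$

In one round, each node gives at most one packet and receives at most one. Receiving alone changes its term by $\mathbf 1[h_v<x]$. Giving alone changes it by $-\mathbf 1[h_v\le x]$. Doing both changes it by $0$, which is at least the sum of these two quantities. A complete node has $\mathbf 1[h_v\le x]=0$. Therefore
$$\Delta F_x\ \ge \sum_{\text{transfers }u\to v}\big(\mathbf 1[h_v<x]-\mathbf 1[h_u\le x]\big).\tag{2}$$
Every term on the right is nonnegative, because $h_v<h_u$.

Call a level $x\in\{H/8,\dots,H-1\}$ *vacant* if no node has height $x$. If the incomplete nodes have $d$ distinct positive heights, then $d^2/2\le M$, so $d<H/2$. Hence at least $3H/8$ levels are vacant in every round.

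Let $x$ be vacant. The source lies above $x$. Some incomplete node has height at most $M/H<H/8$, and so lies below $x$. By connectivity, there is an edge $uv$ with $h_u>x>h_v$.

Node $u$ makes an offer to some $v'$ with $h_{v'}\le h_v$. Node $v'$ accepts an offer from some $u'$ with $h_{u'}\ge h_u$. The transfer $u'\to v'$ contributes $1$ to (2).

So $\sum_xF_x$ grows by at least $3H/8$ per round and reaches $3H^3/8$. This contradicts $\sum_xF_x\le HM<H^3/8$. ∎

### 2.3 Packets in circulation gain holders

A **holder** of a packet is a node whose store contains it. A packet is **live** if it has an incomplete holder.

Complete nodes send only fresh packets. Consequently, once a scattered packet ceases to be live, it never becomes live again.

A forwarding round is **quiet** if no node becomes complete in it. For a scattered packet $p$, define:

- $\nu(p)$, its number of holders at the end of the execution;
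- $\ell(p)$, the number of quiet rounds at whose start it is live.

**Lemma 6.** W.h.p., every scattered packet satisfies $\ell(p)\le 2fL\,\nu(p)$.

*Proof.* Consider a forwarding round at whose start $p$ is live. The set $A$ of its incomplete holders is nonempty and does not contain the source. Once $G_t$ is chosen, select by a fixed rule an edge $uv$ with $u\in A$ and $v\notin A$.

*Case 1: $v$ is complete.* Then $u$ hears a fresh packet, so its store grows. This happens at most $f$ times to each holder. There are therefore at most $f\nu(p)$ rounds of this kind.

*Case 2: $v$ is incomplete.* Then $v$ does not hold $p$. Reveal this round's random choices of all nodes other than $u$. If they already bring $v$ at least $f$ new packets, the round is not quiet. Otherwise call the round a *trial*, and call it *successful* if $u$ sends $p$.

The store of $u$ has fewer than $f$ packets. So, conditionally on everything revealed so far, a trial succeeds with probability at least $1/f$. In a successful trial, $v$ hears at most $f$ new packets, stores them all, and becomes a new holder of $p$. Hence there are at most $\nu(p)-1$ successes.

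Any specified run of $fL$ consecutive trials fails entirely with probability at most $e^{-L}$. By a union bound over labels and starting indices, w.h.p. no such run occurs. Then $p$ has at most $fL\,\nu(p)$ trials.

Every round counted by $\ell(p)$ falls under Case 1 or is a trial. ∎

### 2.4 Proof of Proposition 4

Run $P$ phases, where $P$ is the least integer with
$$P>\frac{(5L+16)m}{H}+\frac{23f\sqrt{LN}}{H^2}.\tag{3}$$
Since $H^2=O(f^{4/3})=O(f\sqrt{LN})$, the running time $2H^2P$ is as claimed.

Assume the conclusion of Lemma 6. Let $Z$ be the final set of complete nodes, and suppose that $|Z|<\min(m,n)$. We show that every phase is of one of four types, and we count the phases of each type.

**(a) The phase begins with fewer than $H$ incomplete nodes.** If such a phase exists, then $m>n-H\ge n/2$, so $f\le LN\le4Lm$.

Every forwarding round has an edge between a complete and an incomplete node, so it enlarges some store. The remaining incomplete nodes allow at most $Hf$ enlargements. There are thus at most $f/H\le4Lm/H$ phases of this type.

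**(b) At least $H/16$ nodes become complete during the phase.** There are at most $16m/H$ such phases.

Now consider a phase of neither type. It has at least $H^2-H/16\ge H^2/2$ quiet rounds. Call a packet scattered in this phase *durable* if its owner is still incomplete at the end of the phase. Each node owns at most $H$ of the phase's packets. By Lemma 5, the number of durable packets is at least
$$H^2/8-H\cdot H/16=H^2/16.$$

A durable packet is live throughout the forwarding rounds of its phase. By Lemma 6, it satisfies
$$\nu(p)\ge \frac{H^2}{4fL}.\tag{4}$$
At least one of the following two cases applies.

**(c) At least $H^2/32$ durable packets of the phase have all their final holders in $Z$.** By (4), these packets occupy at least $H^4/(128fL)$ places in the stores of $Z$. Different phases scatter different packets, and by (1) these stores have at most $2fm$ entries in total. Since $H^3\ge4096f^2$, the number of such phases is at most
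$$\frac{256Lf^2m}{H^4}\le\frac{Lm}{H}.$$

**(d) At least $H^2/32$ durable packets of the phase have a final holder outside $Z$.** These packets are live at the end of the execution, so they have been live ever since they were scattered.

Suppose there are $Q$ such phases. For the $j$-th of them, counted from the end, each of these packets has $\ell(p)\ge jH^2/2$. By Lemma 6 and (1),
$$\frac{H^4Q^2}{128}\le\sum_p\ell(p)\le2fL\sum_p\nu(p)\le4Lf^2n.$$
Hence $Q\le23f\sqrt{LN}/H^2$.

The four counts add up to at most the right side of (3), which is less than $P$. This is a contradiction. ∎

## 3. From one file to gossip

Proposition 4 is most efficient for large files. We therefore merge small files before spreading them everywhere.

**Lemma 7 (merging).** Suppose there are $c\le N$ numbered files, each at a designated node, and all nodes know their sizes. Suppose the sizes sum to at most $S$ and the union of the files has at most $k$ tokens. Then w.h.p. all nodes learn the union in
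$$\tilde O\big(Nk^{2/3}+S\sqrt N+cN\big)$$
rounds.

*Proof.* Discard empty files. While $c\ge2$, do the following.

First, apply Proposition 4 to each file in turn, with $m=\lceil2N/c\rceil$. Every file has at most $k$ tokens and $cm=O(N)$. So this takes $\tilde O(Nk^{2/3}+S\sqrt N)$ rounds in total.

Next, match files by repeated polls. A node that knows two unmatched files proposes its identifier, the two file numbers, and the size of their union. The winning pair is matched and is replaced by its union, held by the winning node. Stop when there is no proposal. This takes $O(cN)$ rounds.

Now no node knows two unmatched files, and each file is known to at least $\min(m,n)$ nodes. So at most $\max(1,n/m)\le c/2$ files are unmatched. At most $3c/4$ files remain, and their total size has not increased.

After $O(\log N)$ iterations, one file remains. Spread it with $m=N$. ∎

**Proof of the main statement of Theorem 1.** There are two parts.

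*Seeding.* Repeat the following $L$ times. A leader announces a random function from a universal hash family with range $\{1,\dots,2k\}$. Such a function has an $O(\log n)$-bit description. Each hash value receives a slot of $\lceil N/\sqrt k\rceil$ rounds. During that slot, every node that knows a token with that hash value broadcasts one such token.

In each repetition, a given token is alone in its slot with probability at least $1/2$. When it is alone, it reaches a new node in each round of the slot until all nodes know it. Thus, after $\tilde O(N\sqrt k)$ rounds, w.h.p. every token is known to at least a $1/\sqrt k$ fraction of the nodes.

Let $K_v$ be the set of tokens known to $v$ at this time. These sets are fixed from now on.

*Collecting.* Choose independent uniformly random nodes $u_1,u_2,\dots$ by polls with fresh random priorities. With $O(\log n)$-bit priorities there are w.h.p. no ties. The adversary cannot influence the outcome of a poll.

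Proceed in stages $a=0,1,\dots,a^*$, where $2^{a^*}$ is the least power of two that is at least $L\sqrt k$. In stage $a$, each $u_i$ with $2^a\le i<2^{a+1}$ forms the file
$$K_{u_i}\setminus\bigcup_{j<2^a}K_{u_j}.$$
It can do so because the earlier stages have made the subtracted set public. The file sizes are announced by polls, and Lemma 7 is applied to these $2^a$ files.

A given token is missed in all stages with probability at most $(1-1/\sqrt k)^{L\sqrt k}\le e^{-L}$. So w.h.p. all tokens become public.

It remains to bound the total file size in each stage. Fix a token and a stage $a\ge1$. The events that the token lies in $K_{u_i}$, for $1\le i<2^{a+1}$, are independent and equally likely. Given that exactly $r$ of them occur, the probability that all $r$ belong to stage $a$ is at most
$$\left(\frac{2^a}{2^{a+1}-1}\right)^r\le(2/3)^r.$$
Hence the token lies in $L$ or more files of stage $a$ with probability at most $(2/3)^L$.

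So w.h.p. every stage has $S\le Lk$ and $c\le2L\sqrt k$. Since $k\le N$, the total time is
$$\tilde O\big(Nk^{2/3}+k\sqrt N+N\sqrt k\big)=\tilde O(nk^{2/3}).\qquad∎$$

## 4. Extensions

### 4.1 Token forwarding: Theorem 1, part 1

Coding was used only in Section 2. To spread a file of $g\le N$ tokens without coding, run the same protocol with $f=gL$. A fresh packet now consists of its label and a uniformly random token of the file.

For the analysis, assign an independent uniform token to every possible label in advance. Consider the ideal execution in which a node is given the file as soon as it has stored $f$ labels. The analysis of Section 2 applies to this execution.

Against an oblivious adversary, the movement of labels is independent of the assigned tokens. So the labels stored by a node when it becomes complete miss a given token with probability at most $(1-1/g)^{gL}\le e^{-L}$. W.h.p. no such node misses any token, and the real execution coincides with the ideal one. The running time grows by at most a factor $O(L)$. ∎

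### 4.2 Connectivity over windows: Theorem 1, part 2

Multiply all durations by $B$, align them with the windows, and count windows in place of rounds. Connectivity was used in four places.

*Polls and seeding.* A value being flooded reaches a new node in every window, until all nodes know it.

*Lemma 5.* Let $x$ be vacant at the start of a window. A node can move to height $x$ only through a transfer between a node above $x$ and a node below $x$. So these two sets of nodes stay unchanged until an edge joins them. Such an edge appears during the window, and in that round $F_x$ increases.

*Lemma 6.* Call a forwarding window quiet if no node becomes complete in it. In a quiet window, $A$ loses no member, and it gains none before an edge leaves it. So if $p$ is live at the start of the window, some round of the window has an edge leaving $A$. Apply the two cases of the proof to every round with such an edge. The same bound follows for the number of quiet windows.

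*Phases of type (a).* In each forwarding window, either a node becomes complete or an edge joins a complete node to an incomplete one. In both cases a store grows.

The rest of the proof is unchanged. ∎

### 4.3 Unknown size: Corollary 2

We use doubling with the verification argument of [KLO]. Each node's token is its identifier together with its input. For $N=2,4,8,\dots$, run Theorem 1 with $k=N$, stopping at its prescribed time bound. Let $K_v$ be the set that $v$ obtains, including its own token.

Node $v$ *rejects* at once if $|K_v|>N$. During $N$ further rounds, a node also rejects if a neighbor has rejected or has a different set.

To compare sets, each node $v$ broadcasts a random field element $z$ and the value $\prod_{y\in K_v}(z-y)$. With field elements of $O(\log n)$ bits, w.h.p. this distinguishes all pairs of nodes with different sets.

Suppose $N<n$. A set of size at most $N$ is shared by at most $N$ nodes, because each node's set contains its own token. These nodes form a proper subset of the network. By connectivity, at least one more of them rejects in every round until all have done so. So all nodes reject and move to the next guess.

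The first guess with $N\ge n$ satisfies $N\le2n$. For this guess, w.h.p. gossip succeeds and nobody rejects. Every node then knows all identifiers and inputs. The running times sum to $\tilde O(n^{5/3})$. ∎

## 5. Exact averaging

We now prove Theorem 3. Random walks move all the inputs into partial sums at a small random set of nodes. We then apply Theorem 1 to those partial sums.

### 5.1 The protocol

Let $s=\lceil N^{5/8}\rceil$. Each node independently becomes a **sink** with probability $\rho=L^2/s$. For large $n$, we have $s\le n$ and $\rho\le1/4$.

In a given round, let $d_u$ be the degree of $u$. Call $u$ a **hub** if $d_u>s$. Every node holds a partial sum, initially its input. For $Ls^2$ rounds, perform these steps:

1. Every node announces its identifier and whether it is a sink.
2. Every node announces its degree. In the same message, each node $u$ that is neither a sink nor a hub, with probability $1/2$, addresses its partial sum to a uniformly random neighbor $v$. It attaches a random integer $\theta\in[d_u,s]$ with $\Pr(\theta\ge j)=d_u/j$ for $d_u\le j\le s$. The sum moves from $u$ to $v$ exactly when $\min(s,d_v)\le\theta$. Both nodes can check this condition.
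3. Every hub that is not a sink passes its whole partial sum to a neighboring sink, if it has one.

Received sums are added, so the total is conserved. In step 2, a node $u$ that is neither a sink nor a hub passes its sum to a given neighbor $v$ with probability
$$w_{uv}=\frac1{2\min\{s,\max(d_u,d_v)\}}.$$
These are Metropolis weights, as in [LO], with the degrees capped at $s$.

### 5.2 Every input reaches a sink

Fix an input. Its **free walk** starts at the input's node and moves with probabilities $w_{uv}$, ignoring the sinks. It is *killed* in a round if it is at a hub of that round, either before or after its move.

The free walk is independent of the set of sinks. We couple it with the protocol so that the input follows the walk until it reaches a sink or the walk is killed.

Let $W_t$ be the walk's transition matrix in round $t$. The rows and columns of hubs are zero. The matrix is symmetric and substochastic, and every nonzero row has diagonal entry at least $1/2$. Its eigenvalues therefore lie in $[0,1]$.

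The next lemma uses a standard Nash-type argument; see [SZ] for related estimates on dynamic graphs. The bound on degrees along a shortest path is the one used for Metropolis walks in [NOSY].

**Lemma 8.** For $1\le\tau\le s^2$, every $\tau$-step transition probability of the free walk is at most $192s/\tau$.

*Proof.* Let $\pi$ be a nonnegative vector with sum at most $1$. Let $g$ be $\pi$ with its hub entries set to zero, and put $q=\|g\|_2^2\le\|\pi\|_2^2$. Then
$$\|W_t\pi\|_2^2\le g^{\mathsf T}W_tg=q-\sum_{uv\in E(G_t)}w_{uv}(g_u-g_v)^2.\tag{5}$$

Suppose $q>2/s$, and let $U=\{v:g_v>q/2\}$. Then $|U|\le 2/q<s\le n$ and $\max_v g_v\ge q$. Take a shortest path $v_0,\dots,v_r$ from a maximizer of $g$ to the complement of $U$.

For $i\le r-2$, all neighbors of $v_i$ lie in $U$. Also, no node is adjacent to more than three nodes of a shortest path. Hence $\sum_{i\le r-2}d_{v_i}\le3s$.

Use $1/w_{uv}\le2s$ on the last two edges of the path and $1/w_{uv}\le2(d_u+d_v)$ on the others. This gives
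$$\sum_{i<r}\frac1{w_{v_iv_{i+1}}}\le16s.$$
The value of $g$ drops by at least $q/2$ along the path. By Cauchy–Schwarz, the sum in (5) is at least $q^2/(64s)$.

It follows that the norm never increases, and that whenever $\|W_t\pi\|_2^2>2/s$,
$$\frac1{\|W_t\pi\|_2^2}\ge\frac1{\|\pi\|_2^2}+\frac1{64s}.$$
So applying any $j$ of the matrices to a unit coordinate vector, with $1\le j\le s^2$ and in any order, gives squared norm at most $\max(2/s,\,64s/j)=64s/j$.

For $\tau\ge2$, split the product of the $\tau$ matrices into two parts, each of length at least $\tau/3$. The matrices are symmetric, so each entry of the product is an inner product of two vectors of the kind just bounded. By Cauchy–Schwarz, it is at most $192s/\tau$. The case $\tau=1$ is trivial. ∎

**Proof of Theorem 3.** Divide the $Ls^2$ rounds into $L$ blocks of length $s^2$. In one block, let $Y$ count the ordered pairs of times at which the free walk is alive and occupies the same node. By Lemma 8, conditionally on the past,
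$$\mathbb E\,Y\le s^2\Big(1+2\sum_{\tau=1}^{s^2}\frac{192s}{\tau}\Big)\le \frac{s^3L}{2},$$
provided $C$ is large enough. So $Y\le s^3L$ with conditional probability at least $1/2$.

If this happens and the walk survives the block, then by Cauchy–Schwarz it visits at least $s^4/Y\ge s/L$ distinct nodes. Over all $L$ blocks, with probability at least $1-2^{-L}$, the walk is killed or visits at least $s/L$ distinct nodes.

The sinks are independent of the walk. So $s/L$ visited nodes contain no sink with probability at most $e^{-\rho s/L}=e^{-L}$.

The graphs are fixed in advance. So a given hub in a given round has no neighboring sink with probability at most $e^{-\rho s}=e^{-L^2}$. W.h.p. every hub in every round has a neighboring sink, and then every input whose walk is killed reaches a sink.

By a union bound, w.h.p. all inputs end at sinks. By a Chernoff bound, w.h.p. there are at most $k=\lceil2\rho N\rceil=\tilde O(n^{3/8})$ sinks.

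Each sink now forms a token from its identifier and its partial sum, and we apply Theorem 1. Every node then adds up the partial sums. The total time is
$$Ls^2+\tilde O(nk^{2/3})=\tilde O(n^{5/4}).$$
Summing the pairs (input, $1$) yields both the sum and $n$, and hence the exact average. ∎

## 6. Cooperative learning

As in [LO], nodes occasionally take independent unbiased measurements of $\mu\in\mathbb R^l$, with variance $\sigma^2$ per coordinate. Assume that $l$ is constant, that measurements are $O(\log n)$-bit fixed-point vectors, and that their times and locations are fixed in advance. Let $S(t)$ be the number of measurements taken anywhere in the network by time $t$. The centralized sample mean has mean squared error $l\sigma^2/S(t)$.

**Corollary 9.** Against an oblivious adversary, there is a protocol with delay parameter $D=\tilde O(n^{5/4})$ and the following guarantee over any polynomial time horizon. W.h.p., at every time $t$ with $S(t-2D)>0$, every node holds the exact sample mean of a predetermined set of measurements that includes all those taken by time $t-2D$. This sample mean has mean squared error at most
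$$\frac{l\sigma^2}{S(t-2D)}.$$
For an adaptive adversary and connectivity over windows of $B$ rounds, the same holds with $D=\tilde O(Bn^{5/3})$.

*Proof.* Divide time into epochs of length $D$. In each epoch, compute the sum and the number of the measurements taken in the previous epoch. Use Theorem 3 in the first setting, and Theorem 1 with one token per node in the second. Every node keeps the running totals and outputs their ratio. ∎

The bound of [LO] decays as $t^{-1+\epsilon}\log t$, after a transient that is more than quadratic in $n$ on a path. The assumptions differ: their links are noisy and analog, whereas ours carry short digital messages reliably.

Theorem 1 also applies beyond means. Any centralized learning algorithm that uses $k\le n$ examples of $O(\log n)$ bits can be run at every node after $\tilde O(nk^{2/3})$ rounds, wherever the examples were observed.

## 7. What remains open

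I do not claim that the exponents $5/3$ and $5/4$ are optimal; nearly linear time may be possible. The protocols use randomness, undirected links, and a handshake within each round. The results therefore leave open deterministic algorithms, directed graphs, and the model of [KLO] in which the graph may change after every single broadcast.

## References

[AALPR] J. Augustine, C. Avin, M. Liaee, G. Pandurangan, R. Rajaraman. Information spreading in dynamic networks under oblivious adversaries. DISC 2016; arXiv:1607.05645.

[CL] B. Charron-Bost, P. Lambein-Monette. Randomization and quantization for average consensus. arXiv:1804.10919.

[D+] D. Dvinskikh, A. Novitskii, D. Yarmoshik, A. Rogozin, V. Matyukhin, A. Gasnikov. Accelerated consensus and decentralized optimization over slowly varying networks. arXiv:2609.33824.

[DMP] A. Das Sarma, A. R. Molla, G. Pandurangan. Fast distributed computation in dynamic networks via random walks. arXiv:1205.5525.

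[DPRSV] C. Dutta, G. Pandurangan, R. Rajaraman, Z. Sun, E. Viola. On the complexity of information spreading in dynamic networks. SODA 2013; see also arXiv:1409.7771.

[DV] G. A. Di Luna, G. Viglietta. Computing in anonymous dynamic networks is linear. FOCS 2022; arXiv:2204.02128.

[HK] B. Haeupler, D. Karger. Faster information dissemination in dynamic networks via network coding. PODC 2011; arXiv:1104.2527.

[KLO] F. Kuhn, N. Lynch, R. Oshman. Distributed computation in dynamic networks. STOC 2010.

[LO] N. E. Leonard, A. Olshevsky. Cooperative learning in multi-agent systems from intermittent measurements. arXiv:1209.2194.

[MS] D. Mosk-Aoyama, D. Shah. Computing separable functions via gossip. PODC 2006.

[NOOT] A. Nedić, A. Olshevsky, A. Ozdaglar, J. N. Tsitsiklis. On distributed averaging algorithms and quantization effects. IEEE Trans. Automatic Control, 2009; arXiv:0711.4179.

[NOSY] Y. Nonaka, H. Ono, K. Sadakane, M. Yamashita. The hitting and cover times of Metropolis walks. Theoretical Computer Science, 2010.

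[O] A. Olshevsky. Linear time average consensus and distributed optimization on fixed graphs. SIAM J. Control and Optimization, 2017.

[OT] A. Olshevsky, J. N. Tsitsiklis. A lower bound for distributed averaging algorithms. arXiv:1003.5941.

[SZ] T. Sauerwald, L. Zanetti. Random walks on dynamic graphs: mixing times, hitting times, and return probabilities. ICALP 2019.
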